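\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Heat}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bn}{\mathbf n}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sS}{\mathscr S}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1.}}
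\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}

\title[Generic structural stability in the Stefan problem]{Morse singularities and structural stability\\ for generic solutions of the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $n\ge2$, the melting time of a generic solution of the one-phase Stefan problem is a topological Morse function, and that the motion of the ice is structurally stable. On any compact set, an open and dense set of solutions has finitely many singular points. These occur at distinct times, each persists in its stratum under perturbation, and nearby solutions are topologically conjugate.

The main step determines how a generic neck of codimension at least two breaks: the gap is asymptotically round, and its radius follows a law of the iterated logarithm with a universal constant.
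\end{abstract}
\maketitle

\section{Introduction}

The one-phase Stefan problem models ice melting in water. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded smooth domain and let $Q=\Omega\times(0,T)$. If $\theta$ is the temperature, then $u=\int_0^t\theta$ solves \cite{Duv}
\begin{equation}\label{eq:stefan}
(\Delta-\de_t)u=\chi_{\{u>0\}},\quad u\ge0,\quad \de_tu>0\text{ in }\{u>0\},\quad u(\cdot,0)=0 .
\end{equation}
We denote by $\sS$ the complete metric space of solutions in $C(\overline Q)$, with the uniform distance. The evolution of the ice $\{u=0\}$ is encoded in the \emph{melting time} $\tau(x)=\sup\{t\le T:u(x,t)=0\}$, whose graph over $\{0<\tau<T\}$ is the free boundary.

Caffarelli \cite{Caf77} showed that the free boundary is smooth away from a closed set $\Sigma(u)$. At each point of this set, $u$ has a unique blow-up $p=\frac12x\cdot Ax$, with $A\ge0$ and $\tr A=1$ \cite{Bla,LM}. The point belongs to the stratum $\Sigma_k(u)$ if $\dim\Ker A=k$, and we call $d=n-k$ its \emph{rank}. Figalli, Ros-Oton and Serra \cite{FRS} proved the optimal bound $n-1$ for the parabolic dimension of $\Sigma$. Their results on the singular times were refined by Colombo \cite{Col}, and Long \cite{Long} recently showed that these times always form a set of dimension zero. Melting rates were studied in \cite{HV,HR,KW} for radial solutions and in \cite{FRT,Long} without symmetry.

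For generic solutions, Colombo and Figalli \cite{CF} proved that the stratum $\Sigma_{n-1}$ is discrete, which lowers the dimension bound to $n-2$. Their theorem does not concern the other strata, such as the necks $\Sigma_1$ in $\R^3$. It also does not say whether the remaining singularities are stable, or what they do to the ice. For mean curvature flow such a theory is now available: nondegenerate cylindrical singularities \cite{SX} are isolated, stable and act as surgeries \cite{SWX}, and they are generic among flows with only spherical and cylindrical singularities \cite{Sze,DHS}. This suggests the following question.
\begin{center}\it
Which singularities does a generic solution have, and is its evolution stable?
\end{center}
We answer it in all dimensions and all strata. Write $\cQ_r=B_r\times(-r^2,r^2)$.

\begin{definition}\label{def:nondeg}
A singular point $X$ of rank $d\ge2$ is \emph{nondegenerate} if there is no unit vector $e\in\R^n$ with $\sup_{X+\cQ_r}|\de_eu|=O(r^{3/2})$. A point of rank one is nondegenerate if the coefficients $b_i$ of its cubic expansion \eqref{eq:cubic} are all positive. A solution is \emph{Morse} on $K\subset Q$ if its singular points in $K$ are nondegenerate and occur at distinct times.
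\end{definition}

\begin{theorem}\label{thm:main}
For every compact set $K\subset Q$, the set $\cG_K$ of solutions that are Morse on $K$ is open and dense in $\sS$. Every $u\in\cG_K$ has finitely many singular points in $K$ and is structurally stable, in the following sense.

Let $F\subset\Omega$ be compact, with the graph of $\tau|_F$ in the interior of $K$, and let $\eps>0$. If $\tilde u\in\sS$ is close enough to $u$, there are a topological embedding $\Phi\colon F\to\Omega$ and an increasing diffeomorphism $\sigma$ of $[0,T]$, both uniformly $\eps$-close to the identity, such that
\[
\tilde\tau\circ\Phi=\sigma\circ\tau\qquad\text{on }F.
\]
\end{theorem}

Thus a single homeomorphism of space matches the two ice sets at all times. The singularities that occur are described by our second theorem.

\begin{theorem}\label{thm:local}
Let $(x_0,t_0)\in\Sigma_k(u)$ be nondegenerate, and write $x-x_0=(y,z)\in(\Ker A)^\perp\times\Ker A$.
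\begin{enumerate}[label=\textup{(\alph*)}]
\item In a fixed neighborhood of $(x_0,t_0)$, every solution $\tilde u$ close enough to $u$ has exactly one singular point. It is nondegenerate and lies in $\Sigma_k(\tilde u)$.
\item There are topological coordinates $(Y,Z)\in\R^{n-k}\times\R^k$ centered at $x_0$ in which $\tau=t_0+|Z|^2-|Y|^2$.
\item If $1\le k\le n-2$ and $\delta$ is small, then as $z\to0$
\[
\max_{|y|\le\delta}\tau(y,z)-t_0=\frac{(1+o(1))|z|^2}{\kappa\log\log(1/|z|)},\qquad
\kappa=\begin{cases}2&\text{if }k=n-2,\\4&\text{if }k\le n-3.\end{cases}
\]
\end{enumerate}
\end{theorem}

For instance, at time $t$ after a generic neck breaks in $\R^3$, each of the two tips has receded by $(1+o(1))\sqrt{2t\log\log(1/t)}$, whatever the data and the matrix $A$.

\begin{corollary}\label{cor:morse}
There is a residual set $\cG\subset\sS$ such that, for $u\in\cG$, the whole of $\Sigma(u)$ is discrete and Theorem~\ref{thm:local} applies at each of its points.

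Suppose also that the ice $I$ at a nonsingular time $t_1>0$ is a compact subset of $\Omega$ and melts completely before time $T$. If $N_k$ is the number of points of $\Sigma_k(u)$ after time $t_1$, then $N_k\ge\dim H_k(I;\mathbb Q)$ and $\sum_k(-1)^kN_k=\chi(I)$.
\end{corollary}

So the topology of the ice forces points in the lower strata, and no further stratum can be removed by perturbation. In rank at least two, the law in (c) is equivalent to nondegeneracy when $k\ge1$. For smooth increasing data, so is persistence with Lipschitz displacement (Remark~\ref{rem:converse}). We do not prove that topological stability alone implies the Morse property.

\subsection{Strategy of the proof}
At a point of rank at least two, the ice collapses onto a subspace of zero capacity. Differences of solutions therefore satisfy a three-annulus lemma in the sense of Simon \cite{Sim}. This shows that nondegenerate points are isolated, uniformly under perturbation. Together with a controllability result, it also exhibits the degenerate points as critical points of a map between spaces of equal dimension, so Sard's argument removes them. Detecting degeneracy through the fast decay of a derivative, and removing it with first-order perturbations, parallels \cite{Sze,DHS}. In rank one we take the density of nondegeneracy from \cite{CF}.

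The main difficulty is to pass from isolation to stability. At scale $r$, the Hessian of $-\tau$ is represented by the matrix $D^2u/\theta$. Nondegeneracy makes this matrix invertible but does not determine its signature, and its block on $\Ker A$ tends to zero. We average $D^2u$ against a positive solution $\Gamma$ of the adjoint linearized problem, with pole at the singular point. Since $D^2u$ is caloric in the water and equals $\nu\otimes\nu$ on the free boundary, the average $\bB$ is almost monotone in $s=\log(1/r^2)$. Up to normalization,
\[
\frac{d}{ds}\bB^{-1}\approx-\int_{\de\{u>0\}}x\otimes x\;V^2\,|\nabla\Gamma|,
\]
where $V$ is the speed of the free boundary. The right-hand side no longer involves $\bB$, and on $\Ker A$ it has order $1/s$. Its divergence fixes the signature, and its exact size gives (c).

Along the way we need the size of the temperature and of the ellipsoidal cross-sections of the ice. Precise results of this kind are in \cite{Long}, which also computes the forward profile in rank one; we prove directly what we use. Formal asymptotics for cusps in the undercooled problem can be found in \cite{HMV}.

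\subsection{Structure of the paper}
Section~\ref{sec:prelim} recalls known facts and describes $\tau$ near a singular point. Section~\ref{sec:linear} studies the linearized operator, and Section~\ref{sec:neck} proves the iterated logarithm law. Section~\ref{sec:rankone} treats rank one and completes the proof of Theorem~\ref{thm:local}. Perturbations are constructed in Section~\ref{sec:perturb}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}.

\section{Preliminary results}\label{sec:prelim}

Let $\Heat=\Delta-\de_t$, $\Heat^*=\Delta+\de_t$, $\theta=\de_tu$ and $\|v\|_r=\sup_{\cQ_r}|v|$. We write $\cK$ for the heat kernel, $G(X)=\cK(-X)$, and $\cP$ for the set of polynomials $\frac12x\cdot Ax$ with $A\ge0$ and $\tr A=1$. The temperature, melting time and speed of $u_r=r^{-2}u(rx,r^2t)$ are $\theta_r,\tau_r,V_r$.

A \emph{Jacobi field} of $u$ is a continuous function that is caloric in $\{u>0\}$ and vanishes in $\{u=0\}$. Examples are $\theta$, $\de_eu$ and $x\cdot\nabla u+2t\theta-2u$.

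When the origin is singular, $p=\frac12x\cdot Ax$ is its blow-up and $x=(y,z)\in(\Ker A)^\perp\times\Ker A=\R^d\times\R^k$. We call $\{y=0\}\subset\R^{n+1}$ the \emph{axis}. Convergence \emph{off the axis} means locally uniform convergence in its complement.

\subsection{Known results}
We use the following facts. For (K1)--(K4) see \cite[Sections 3, 5 and 6]{FRS} and \cite{Caf77,Caf78,CaF,KN,Bla,LM}.

\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item $D^2u$ is locally bounded and $\theta$ is continuous. On $X+\cQ_r$, with $X$ on the free boundary, $\theta+(D^2u)_-\le C|\log r|^{-c}$. The constants are locally uniform, so uniformly convergent solutions converge in $C^1_{\rm loc}$.

\item $\tau$ is locally Lipschitz in $\{0<\tau<T\}$. Near a regular point $\tau$ is smooth, $\nabla\tau\ne0$, and $u=\frac12f\,(t-\tau)_+^2$ with $f$ smooth. With $V=1/|\nabla\tau|$, the limits from the water on the regular free boundary are
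\begin{equation}\label{eq:fb}
f=\de_t\theta=V^2,\quad|\nabla\theta|=V,\quad D^2u=V^2\nabla\tau\otimes\nabla\tau,\quad\nabla u/\theta=-\nabla\tau .
\end{equation}
If $u_j\to u$, then $\tau_j\to\tau$ locally uniformly. Near a regular point of $u$, the free boundary of $u_j$ is regular for large $j$ and the convergence is $C^2$.

\item (Monneau's formula.) If $0\in\Sigma(u)$, $p'\in\cP$ and $\zeta$ is a spatial cutoff, then $r^{-4}\int_{\{t=-r^2\}}\zeta^2(u-p')^2G+Ce^{-1/r}$ is nondecreasing in $r$. Consequently, if $u_j\to u$ and $\Sigma(u_j)\ni X_j\to0$, then $0\in\Sigma(u)$ and $r^{-2}\|u_j(X_j+\cdot)-p\|_r\to0$ as $(j,r)\to(\infty,0)$.

\item If $v$ is a Jacobi field or a difference of two solutions, then $v_\pm$ are subcaloric and $\|\nabla v\|_{L^2(\cQ_1)}\le C\|v\|_{L^2(\cQ_2)}$. For differences, $\de_tv$ obeys the same bound. Nonnegative subcaloric functions satisfy $\|v\|_{1}\le C\|v\|_{L^{1/2}(\cQ_2)}$, also on backward cylinders.

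\item (\cite[Theorem 4.3]{Col}, \cite[Theorem 2.9, Corollary 2.11]{CF}.) If $0\in\Sigma_{n-1}(u)$ then, after a rotation, $u=\frac12x_n^2+q+O((|x|^2+|t|)^{3/2+c})$ for $t\le0$, where
\begin{equation}\label{eq:cubic}
q=|x_n|\Big(\alpha t+\gamma x_n^2-\sum_{i<n}b_ix_i^2\Big)+x_nP(x,t).
\end{equation}
Here $\alpha>0$, $b_i\ge0$, $6\gamma=\alpha+2\sum b_i$, and $P$ is a parabolically $2$-homogeneous polynomial, even in $x_n$, with $\Heat(x_nP)=0$. If $u_j\to u$ and $\Sigma_{n-1}(u_j)\ni X_j\to0$, the expansions at $X_j$ hold with uniform constants and their terms converge.

\item (\cite[Section 7, proof of Theorem 1.1]{CF}.) For compact $K\subset Q$, the solutions whose rank-one points in $K$ are all nondegenerate form an open dense subset of $\sS$.
\end{enumerate}

\subsection{Positivity and the ridge}
The first lemma is the classical barrier argument for the obstacle problem; compare \cite[Proposition 3.7]{FRS}.

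\begin{lemma}\label{lem:pos}
Let $u$ be a solution in $\cQ_1$, $\eps_0=\frac1{16n}$ and $\cL\in\{\Heat,\Heat^*\}$. Let $\psi$ be continuous in $\{u>0\}$, with $\cL\psi\le\frac14$ and $\psi\ge u-\eps_0$ there, and with $\liminf\psi\ge0$ at the free boundary. Then $\psi\ge u$ in $\{u>0\}\cap\cQ_{1/2}$. For $\cL=\Heat$, the same holds with both cylinders restricted to $t<0$.
\end{lemma}
\begin{proof}
Fix $(x_0,t_0)\in\cQ_{1/2}$ in the water. Consider the cylinder $|x-x_0|<\frac12$, $|t-t_0|<\frac14$, taken backward from $t_0$ for $\Heat$ and forward for $\Heat^*$. Since $\cL u\ge1$ in the water, $\psi-u+\frac{|x-x_0|^2}{4n}+\frac{|t-t_0|}4$ is a supersolution there. It is nonnegative on the parabolic boundary of this region, hence at $(x_0,t_0)$.
\end{proof}

Taking for $\psi$ a large multiple of $\theta$, we get $\theta\ge cu$ near every free boundary point.

\begin{lemma}\label{lem:ridge}
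Let $0\in\Sigma_k(u)$ and $\cB=\{|y|\le\delta,\ |z|\le\delta'\}$, with $\delta'\ll\delta\ll1$. For all $\tilde u$ close to $u$, in a fixed neighborhood of the origin,
\begin{equation}\label{eq:convex}
D^2\tilde u\ge-C\tilde\theta I,\qquad D^2_y\tilde u\ge\tilde\theta I\qquad\text{in }\{\tilde u>0\}.
\end{equation}
Moreover, the following hold in $\cB$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\tilde\tau(\cdot,z)$ has convex superlevel sets and a unique maximum point $\tilde y(z)$, which is interior and continuous in $(z,\tilde u)$. We call the graph of $\tilde y$ the \emph{ridge} and set $\tilde m(z)=\tilde\tau(\tilde y(z),z)$. Off the ridge, the free boundary is regular and $(y-\tilde y(z))\cdot\nabla_y\tilde\tau<0$.
\item At a regular point of the ridge, $D_y^2\tilde\tau<0$, the functions $\tilde y,\tilde m$ are smooth, and $\nabla\tilde\tau=(0,\nabla\tilde m)\ne0$.
\item The ridge point over an interior local minimum of $\tilde m$ lies in $\Sigma_k(\tilde u)$.
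\end{enumerate}
\end{lemma}
\begin{proof}
The second difference quotients $\delta^2_e\tilde u$ are supercaloric in the water and nonnegative on the ice. Fix $r$ small and take $\tilde u$ close to $u$. By (K1), $\tilde\theta_r+(D^2\tilde u_r)_-$ is small in $\cQ_2$, and $\tilde u_r$ is $C^2$-close to $p$ on $\{\tilde u_r\ge\eps_0/4\}$. So Lemma~\ref{lem:pos} applies to $\delta_e^2\tilde u_r+C(u,r)\tilde\theta_r$ and, when $e\perp\Ker A$, to $C(A)(\delta_e^2\tilde u_r-\tilde\theta_r)$. This gives \eqref{eq:convex}.

Let $e\perp\Ker A$ be a unit vector. At a regular point with $\de_e\tilde\tau=0$, (K2) gives $\de_{ee}\tilde u/\tilde\theta\to-\de_{ee}\tilde\tau$ as $t\downarrow\tilde\tau$, so $\de_{ee}\tilde\tau\le-1$. At a singular point in $\cB$, the matrix $\tilde A$ is close to $A$ by (K3), so $e\cdot\tilde Ae>0$ and $\tilde\tau$ has a strict local maximum in the direction $e$. Thus, on a line parallel to $e$, every point is either a strict local maximum or regular with $\de_e\tilde\tau\neq0$. In particular there are no local minima, and there is at most one local maximum. For small $\delta'$, the values of $\tilde\tau$ on $\{|y|=\delta\}$ are below those on $\{y=0\}$. This proves (i), and (ii) follows from the implicit function theorem.

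In (iii) the point is singular by (ii). At its melting time the ice contains the nearby part of the ridge, so limits of secants of the ridge at that point lie in $\Ker\tilde A$. Since $\tilde A$ is positive definite in the $y$ directions, $\Ker\tilde A$ projects injectively, and therefore bijectively, onto $\R^k$.
\end{proof}

\section{Properties of the linearized operator}\label{sec:linear}

In this section $0\in\Sigma(u)$ has rank $d\ge2$. We call $v$ \emph{flat} at the origin if $\|v\|_r=O(r^{3/2})$.

A bounded continuous function $v$ is \emph{$\delta$-thin} in $\cQ_r$ if $|v|$ is subcaloric and $v$ is caloric in $\cQ_r\cap\{|y|>\delta r\}$. The axis is removable for bounded caloric functions. Hence a bounded sequence of $\delta_j$-thin functions with $\delta_j\to0$ has a subsequence converging to a caloric function, smoothly off the axis and in $L^1_{\rm loc}$. By (K4), if the sequence has supremum one on an interior subcylinder, the limit is nonzero.

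Suppose that $u_j,u_j'\to u$ are all singular at the origin. By (K3), for every $\delta>0$ there is $r_0$ such that, for large $j$, the functions $u_j-u_j'$, $u_j-p$ and the Jacobi fields of $u_j$ are $\delta$-thin in $\cQ_r$ for all $r\le r_0$.

\subsection{Three annuli and ratios}

\begin{lemma}\label{lem:three}
Let $\gamma\in\{\frac12,\frac32,\frac52\}$. There are dimensional constants $\lambda,\delta,C$ with the following property. Let $v$ be $\delta$-thin in $\cQ_r$ for all $r\le r_0$, and let $f(r)=r^{-\gamma}\|v\|_r$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f$ is bounded, then $f(r)\le Cf(r')$ for $r\le r'\le r_0$.
\item If $f(\lambda r_1)>f(r_1)$ for some $r_1\le r_0$, then $f(r')\le Cf(r)$ for $r\le r'\le r_1$. Such an $r_1$ exists if $f$ is unbounded.
\end{enumerate}
\end{lemma}
\begin{proof}
If $v$ is caloric in $\cQ_1$, comparison with its Taylor polynomial of parabolic degree $\gamma-\frac12$ gives $\lambda^{-\gamma}\|v\|_{2\lambda}\le C\lambda^{1/2}\max\{f(1),f(\lambda^2)\}$. Fix $\lambda$ small. By compactness and (K4), for small $\delta$ thin functions satisfy
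\[
f(\lambda r)\le\tfrac12\max\{f(r),f(\lambda^2r)\}\qquad\forall\,r\le r_0 .
\]
So, once the sequence $f(\lambda^ir)$ increases, it at least doubles at every later step. Both claims follow, since $\|v\|_r$ is monotone in $r$.
\end{proof}

\begin{lemma}\label{lem:ratio}
Let solutions $u_j$ converge locally uniformly to $p$ in an open set $U$, and let $\cL\in\{\Heat,\Heat^*\}$. Let $\vartheta_j\ge0$ and $\varphi_j$ be continuous and vanish in $\{u_j=0\}$. Assume that $\vartheta_j,\varphi_j,\cL\vartheta_j,\cL\varphi_j$ are locally uniformly bounded in $\{u_j>0\}$, and that $\vartheta_j\to1$ and $\varphi_j\to\varphi\in C(U)$ off the axis. Then $\varphi_j/\vartheta_j-\varphi\to0$ uniformly on $\{u_j>0\}\cap U'$ for every $U'\Subset U$.
\end{lemma}
\begin{proof}
Fix $X\in U$ on the axis and $\eps>0$, and let $v_j=\varphi_j-\varphi(X)\vartheta_j$. We have $\cL|v_j|\ge-C$ across the free boundary, and $v_j\to\varphi-\varphi(X)$ in $L^1_{\rm loc}$. Hence $|v_j|\le\eps\eps_0/4$ in $X+\cQ_\varrho$, if $\varrho$ is small and $j$ is large. After rescaling by $\varrho$ about $X$, Lemma~\ref{lem:pos} applies to $\psi=2(\vartheta_j\pm v_j/\eps)$, because $\cL\psi=O(\varrho^2/\eps)$. Thus $|v_j|\le\eps\vartheta_j$ in $X+\cQ_{\varrho/2}$, and a covering argument concludes.
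\end{proof}

\subsection{Blow-ups of the first derivatives}
Fix a unit vector $e_*\perp\Ker A$ and set
\[
a(r)=\theta(re_*,0),\qquad\beta(r)=D^2u(re_*,0)/a(r).
\]

\begin{lemma}\label{lem:blow}
Let $u_j\to u$, $0\in\Sigma(u_j)$ and $r=r_j\to0$. Let $u_r,\theta_r,\tau_r,a,\beta$ refer to $u_j$ at scale $r_j$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\theta_r/a$ is locally bounded and tends to $1$ off the axis.
\item Let the origin be nondegenerate for $u$. Then $\beta$ is invertible for large $j$, and $|\beta^{-1}|\le Cr^{-1/2}$. The Jacobi fields $\mathbf w=a^{-1}\beta^{-1}\nabla u_r$ tend to $x$ off the axis, and $\|\mathbf w\|_R\le CR^{3/2}$ for $1\le R\le r_1/r$, with $r_1=r_1(u)$. Locally uniformly on the regular free boundary,
\begin{equation}\label{eq:grad}
\beta^{-1}\nabla\tau_r=-x+o(1).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The hypothesis of Lemma~\ref{lem:three}(b) is open under uniform convergence. Since $\theta\ge cu$, it holds for $\theta$ with $\gamma=\frac52$, and so it holds for $\theta_j$. Therefore $\theta_r/\|\theta_r\|_1$ subconverges to a nonzero, nonnegative caloric polynomial of degree at most two on $\R^{n+1}$. Such a polynomial is constant, which proves (i).

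By nondegeneracy and compactness of the sphere, Lemma~\ref{lem:three}(b) with $\gamma=\frac32$ applies to $\de_eu_j$, uniformly in $|e|=1$ and in large $j$. As $\|\nabla u_j\|_\varrho\le C\varrho$, part (a) applies with $\gamma=\frac12$. So, for any unit vectors $e=e_j$, we have $\|\de_eu_r\|_1\ge cr^{1/2}$, and $\de_eu_r/\|\de_eu_r\|_1$ subconverges to $\xi\cdot x$ with $\xi\ne0$. Taking gradients at $(e_*,0)$ gives $a\beta e/\|\de_eu_r\|_1\to\xi$. Hence $a|\beta e|\asymp\|\de_eu_r\|_1$ uniformly in $e$, and $\beta$ is invertible. Choosing $e$ parallel to the columns of $\beta^{-1}$ gives the claims on $\mathbf w$. Finally, \eqref{eq:grad} follows from Lemma~\ref{lem:ratio} and \eqref{eq:fb}.
\end{proof}

With $u_j=u$, part (i) shows that $a$ is \emph{slowly varying}: $a(\lambda r)/a(r)\to1$ locally uniformly in $\lambda>0$. In particular $a(r)\ge c_\eps r^\eps$ for every $\eps>0$, while $a(r)\to0$ by (K1). Lemma~\ref{lem:pos}, applied to $2\theta_r/a\pm\frac{\eps_0}2\varphi(r\cdot,r^2\cdot)/\|\varphi\|_r$, shows that for small $r$ every Jacobi field satisfies
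\begin{equation}\label{eq:BH}
|\varphi|\le C\,\|\varphi\|_r\,\theta/a(r)\qquad\text{in }\cQ_{r/2}.
\end{equation}

\begin{lemma}\label{lem:flat}
Let $u_j,u_j'\to u$, $\Sigma(u_j)\ni X_j\to0$ and $\Sigma(u_j')\ni X_j'\to0$. Let $v_j$ be either a multiple of $u_j(X_j+\cdot)-u_j'(X_j'+\cdot)$, or a flat Jacobi field of $u_j(X_j+\cdot)$. If $v_j\to v$ uniformly near the origin, then $v$ is flat.
\end{lemma}
\begin{proof}
Each $v_j$ is flat, so Lemma~\ref{lem:three}(a) gives $\|v_j\|_r\le Cr^{3/2}$ uniformly in $j$.
\end{proof}

\begin{proposition}\label{prop:unique}
If the origin is nondegenerate, every solution close to $u$ has at most one singular point in a fixed neighborhood of the origin, and this point is nondegenerate.
\end{proposition}
\begin{proof}
Degeneracy passes to limits by Lemma~\ref{lem:flat}. Suppose that $X_j\ne X_j'$ are singular points of $u_j\to u$ and tend to $0$. Then $[u_j(X_j+\cdot)-u_j(X_j'+\cdot)]/|X_j-X_j'|$ subconverges to $\de_eu+\sigma\theta$, with $(e,\sigma)\ne0$. This function is flat by Lemma~\ref{lem:flat}. Since $\|\nabla u\|_r\le Cr$ and $a(r)\ge cr^{1/2}$, we get $\sigma=0$, contradicting nondegeneracy.
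\end{proof}

\section{The iterated logarithm law}\label{sec:neck}

In this section the origin is nondegenerate, $d\ge2$ and $k\ge1$. By Proposition~\ref{prop:unique} it is the only singular point nearby. Let $m$ be the function of Lemma~\ref{lem:ridge} for $u$. Our goal is the following.

\begin{proposition}\label{prop:law}
As $z\to0$, $\ \displaystyle\nabla m(z)=\frac2\kappa\,\frac{z+o(|z|)}{\log\log(1/|z|)}$.
\end{proposition}

We let $r\to0$ along an arbitrary sequence and pass to subsequences freely. Estimates that do not involve the limits then hold for all small $r$. We write $a=a(r)$, and $r_1>0$ is a small fixed radius.

\subsection{The shape of the ice}
The first lemma builds on the second blow-up analysis of \cite[Section 6]{FRS}.

\begin{lemma}\label{lem:second}
The functions $(u_r-p)/a$ are locally bounded and converge off the axis to $q=t+\frac12x\cdot Mx$, where $\tr M=1$ and $|M|\le C$. Set $h(z,t)=-q(0,z,t)$. Locally uniformly on the regular free boundary,
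\begin{equation}\label{eq:selfsim}
\nabla_z\tau_r=\nabla_zh+o(1),\qquad-y\cdot\nabla_y\tau_r=2h+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $w=u-p$. Lemma~\ref{lem:three}(a) applies to $w$ with $\gamma=\frac32$. Part (b) applies with $\gamma=\frac52$, since $cr^{1/4}\le a\le Cr^{-2}\|w\|_{2r}$. So $w(r\cdot,r^2\cdot)/\|w\|_r$ converges to a nonzero polynomial $q_0=\alpha t+\frac12x\cdot Mx$, with $\alpha=\tr M=\lim r^2a/\|w\|_r$. For the first claim it suffices to show $\alpha>0$.

If $\alpha=0$, then \eqref{eq:convex} gives $M_{zz}\ge0$. Compare Monneau's quantity at radius $r$ with its limit at $0$, expand the square, and divide by $r^{-2}\|w\|_r$. In the limit, $\int_{\{t=-1\}}q_0(p-p')G\ge0$ for all $p'\in\cP$; that is, $\tr(MA')\le\tr(MA)$. Hence the range of $A$ lies in the top eigenspace of $M$. Then $0=\tr M\ge d\lambda_{\max}(M)$, so $M=0$, a contradiction.

The Jacobi fields $\nabla_zu_r/a$ and $(x\cdot\nabla u_r+2t\theta_r-2u_r)/a$ do not change if $u_r$ is replaced by $u_r-p$. They are therefore locally bounded by (K4), and converge to $\nabla_zq$ and $0$. Lemma~\ref{lem:ratio} gives $\nabla_z\tau_r=\nabla_zh+o(1)$ and $x\cdot\nabla\tau_r=2t+o(1)$, whence \eqref{eq:selfsim}.
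\end{proof}

Let $E_r(z,t)=\{y:u_r(y,z,t)=0\}$ be the convex slices of the ice in the rescaled box $\cB$, and let $E_r=E_r(0,-1)$. Set $D=\{(z,t):t<0,\ h>0\}$ and
\[
\rho=\rho(r)=\max_{E_r}|y|,\qquad\mu=\tfrac d2|E_r|,\qquad
\Lambda=\begin{cases}d-2&\text{if }d\ge3,\\1/\log(1/\rho)&\text{if }d=2.\end{cases}
\]

\begin{lemma}\label{lem:slices}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rho$ is slowly varying, and $E_r(z,t)\subset B_{C(R)\rho}$ for $|z|\le R$ and $t\ge-R^2$.
\item $\mu\asymp\rho^d$ and $\rho^2\asymp\Lambda a$.
\item Locally uniformly in $D$, we have $V_r\le C\rho$ and $V_r|\nabla_y\tau_r|\to1$ on $\de E_r(z,t)$, and
\[
\int_{\de E_r(z,t)}V_r=(1+o(1))\mu h^{\frac d2-1},\qquad
\int_{\de E_r(z,t)}V_r^3=(1+o(1))\frac{\Lambda a}{2h}\,\mu h^{\frac d2-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\step1 On the ridge, \eqref{eq:selfsim} gives $h=o(1)$ as long as $(z,t)$ stays bounded. By continuity from $z=0$, the rescaled function $m$ tends to $-\frac12z\cdot M_{zz}z$. So the slices over compact subsets of $D$ are nonempty. On their boundaries $y\cdot\nabla_y\tau_r<0$, so they contain $y=0$ in their interior.

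Let $\varrho(\omega,z,t)$ be their radial function. Differentiating $\tau_r(\varrho\omega,z)=t$ and using \eqref{eq:selfsim} gives $\nabla_{z,t}\log(\varrho/\sqrt h)\to0$. Since $D$ is connected, locally uniformly in $D$,
\begin{equation}\label{eq:sandwich}
(1-o(1))\sqrt h\,E_r\subset E_r(z,t)\subset(1+o(1))\sqrt h\,E_r .
\end{equation}
This proves (i), because $E_{\lambda r}=\lambda^{-1}E_r(0,-\lambda^2)$ and the slices decrease in time.

\step2 Let $E_r/\rho\to E$ in the Hausdorff sense. Let $\chi_r$ be the indicator of $\{u_r=0\}\cap\cQ_3$ and let $\Pi_r=\cK*\chi_r$. Since $\Heat(u_r-p)/a\to0$ in distributions, $\|\chi_r\|_{L^1}=o(a)$. So the caloric functions $(u_r-p-\Pi_r)/a$ converge to $q$ in $C^1_{\rm loc}(\cQ_3)$. At the point $(0,0,-1)$ of the ice this gives
\begin{equation}\label{eq:height}
\Pi_r(0,0,-1)=(1+o(1))a .
\end{equation}
By (i), $a\le C\rho^2\log(1/\rho)=o(\rho)$.

Let $\cN$ be the Newtonian potential of $E\subset\R^d$, so that $-\Delta\cN=\chi_E$. By \eqref{eq:sandwich}, $\chi_r(\rho y,\rho z,-1+\rho^2t)\to\chi_E(y)$ almost everywhere. By (i), these functions are dominated by $\chi_{\{|y|\le C\}}$, and $\iint|\nabla_y\cK|\,dz\,dt=C|y|^{1-d}$. Dominated convergence gives $\rho^{-1}\nabla_y\Pi_r(\rho y,0,-1)\to\nabla\cN(y)$ boundedly. Hence
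\[
\rho^{-2}u_r(\rho y,0,-1)\to U=p+\cN-\cN(0).
\]
The function $U$ is nonnegative and vanishes on $E$. If $|E|=0$, then $U=p$ would vanish at a unit vector of $\R^d$, which is impossible. So $E$ is a convex body and $U$ solves the obstacle problem. By convexity, all points of $\de E$ are regular, and $\de E$ is smooth \cite{Caf77,KN}. (In fact $E$ is an ellipsoid \cite{Dive}, but we do not need this.)

We now evaluate \eqref{eq:height}. If $d\ge3$, dominated convergence applies again. If $d=2$, the region outside $\{|z|\le\varrho,\ |t+1|\le\varrho^2\}$ contributes $O_\varrho(\rho^2)$, and inside it we use \eqref{eq:sandwich}; then we let $\varrho\to0$. The result is
\begin{equation}\label{eq:arho}
a\sim\rho^2\cN(0)\quad(d\ge3),\qquad a\sim\frac{|E|}{2\pi}\rho^2\log\frac1\rho\quad(d=2).
\end{equation}
This proves (ii).

\step3 The function $J=y\cdot\nabla U-2U$ is harmonic outside $E$ and vanishes on $\de E$, where $\nabla J=(y\cdot\nu)\nu$. At infinity, $J\to2\cN(0)$ if $d\ge3$, while $J=\frac{|E|}\pi\log|y|+c+O(1/|y|)$ if $d=2$. Integrating the Rellich identity
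\[
\operatorname{div}\big(2(y\cdot\nabla J)\nabla J-|\nabla J|^2y\big)=(2-d)|\nabla J|^2
\]
outside $E$, we find that $\int_{\de E}(y\cdot\nu)^3$ equals $2(d-2)\cN(0)\,d|E|$ if $d\ge3$, and $2|E|^2/\pi$ if $d=2$. By \eqref{eq:arho}, in both cases
\[
\rho^2\int_{\de E}(y\cdot\nu)^3\sim2\Lambda a\,d|E|,\qquad\int_{\de E}y\cdot\nu=d|E| .
\]
On $\de E_r(z,t)$, \eqref{eq:selfsim} gives $|\nabla_y\tau_r|=(2h+o(1))/(y\cdot\nu)\ge c/\rho$ and $|\nabla_z\tau_r|\le C$. So $V_r=(1+o(1))(y\cdot\nu)/(2h)$. The integrals of $y\cdot\nu$ and $(y\cdot\nu)^3$ are continuous under Hausdorff convergence of convex bodies, and (iii) follows from \eqref{eq:sandwich}.
\end{proof}

\begin{lemma}\label{lem:osc}
There are constants $c_r\sim a$ such that, with derivatives taken in the water,
\[
\|\theta_r-c_r\|_{L^1(\cQ_R)}+\|\nabla\theta_r\|_{L^1(\cQ_R)}+\|\de_t\theta_r\|_{L^{1/2}(\cQ_R)}\le C(R)\rho^d .
\]
Moreover, $|\de_t\theta_r|\le Ca$ on compact subsets of $\R^d\times D$.
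\end{lemma}
\begin{proof}
The measure $\Heat\theta_r$ is the image of Lebesgue measure under $x\mapsto(x,\tau_r(x))$. By Lemma~\ref{lem:slices}(i), its mass in $\cQ_R$ is at most $C\rho^d$. Let $O(r)=\inf_c\|\theta_r-c\|_{L^1(\cQ_1)}$. Subtracting the heat potential of this measure gives $O(\lambda r)\le C\lambda O(r)+C_\lambda\rho(r)^d$. Since $\rho$ is slowly varying, iteration yields $O(r)\le C\rho^d=o(a)$. The bounds on the derivatives follow from the $L^1$ gradient estimate and the weak $L^1$ Calder\'on--Zygmund estimate \cite[Theorem 3.5]{FRS}.

Over compact subsets of $D$, the boundary values of $\de_t\theta_r$ are $V_r^2\le C\rho^2$. So $(|\de_t\theta_r|-C\rho^2)_+$ is subcaloric there, and (K4) gives $|\de_t\theta_r|\le C\rho^2\le Ca$.
\end{proof}

\subsection{The adjoint solution}
For $t<0$ the free boundary near the origin is smooth, so all integrations by parts below are classical.

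\begin{lemma}\label{lem:adjoint}
For some $r_0>0$ there is a continuous function $\Gamma\ge0$ on $B_{r_0}\times(-r_0^2,0)$, with $\Heat^*\Gamma=0$ in the water and $\Gamma=0$ in the ice, with the following properties. Let $\Gamma_r=ar^n\Gamma(rx,r^2t)$, and let $d\omega_r=|\nabla\Gamma_r|\,dS\,dt$ on the free boundary of $u_r$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Gamma_r\le Ce^{-c|x|^2}$ for $-3\le t\le-\frac12$, and $\Gamma_r\to G$ off the axis.
\item For $f\in C_c(D)$, with $G=G(0,z,t)$,
\begin{align*}
\int f\,d\omega_r&=\frac\mu a\Big(\int fGh^{\frac d2-1}\,dz\,dt+o(1)\Big),\\
\int fV_r^2\,d\omega_r&=\Lambda\mu\Big(\frac12\int fGh^{\frac d2-2}\,dz\,dt+o(1)\Big).
\end{align*}
\item $\omega_r(\{R-1\le|x|\le R,\ -2\le t\le-1\})\le Ce^{-cR^2}\mu/a$ for $1\le R\le r_1/r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf g(X,Y)\le\cK(X-Y)$ be the Green function of $\{u>0\}\cap\cQ_{r_0}$ \cite{Doob}, extended by zero. By the maximum principle, $\mathbf g(\cdot,Y)\le C_Y\theta$ away from $Y$, so it is a Jacobi field there. Let $X_i=(0,1/i)$. By \eqref{eq:BH}, the functions $\mathbf g(X_i,\cdot)/\theta(X_i)$ satisfy the bound in (i), after rescaling, for large $i$. Let $\Gamma$ be a subsequential limit.

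Fix $Y$ off the axis, at a negative time. The difference between $\cK(\cdot-Y)$ and the rescaled Green function is locally bounded. Any limit of it is bounded and caloric, by removability of the axis, and vanishes before the time of $Y$. Hence it is zero. Lemma~\ref{lem:ratio}, applied near the origin with $\vartheta=\theta_r/a$, then gives $\Gamma_r(Y)\to G(Y)$.

By Lemma~\ref{lem:osc}, $\Heat^*\theta_r/a=2\de_t\theta_r/a$ is locally bounded over $D$. So Lemma~\ref{lem:ratio} with $\cL=\Heat^*$ gives $a\Gamma_r/\theta_r\to G$ up to the free boundary. There it reads $|\nabla\Gamma_r|=(G+o(1))V_r/a$, and (ii) follows from Lemma~\ref{lem:slices}(iii).

If $f$ is smooth up to the free boundary and has compact spatial support, then
\begin{equation}\label{eq:green}
\frac d{dt}\int f\,\Gamma\,dx=\int_{\de\{u(\cdot,t)>0\}}f\,|\nabla\Gamma|\,dS-\int\Gamma\,\Heat f\,dx .
\end{equation}
Let $\phi\ge0$ be a cutoff equal to one on the set in (iii) and supported in its $\frac12$-neighborhood. Apply the rescaled \eqref{eq:green} to $f=\phi\,(1-\theta_r/c_{4Rr})$ and integrate in time. By (i) and Lemma~\ref{lem:osc} at scale $4Rr$,
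\[
\int\phi\,d\omega_r=\int\Gamma_r\Heat f\le CR^Ce^{-cR^2}\rho(4Rr)^d/a(4Rr).
\]
Since $\rho$ and $a$ are slowly varying, this gives (iii).
\end{proof}

\subsection{The Riccati equation}

\begin{proof}[Proof of Proposition~\ref{prop:law}]
Fix $0\le\eta\in C_c^\infty(-2,-1)$ with $\int\eta=1$, and a cutoff $0\le\zeta\in C_c^\infty(B_{r_1})$ equal to one near $0$. With $\zeta_r=\zeta(r\cdot)$, define
\[
\bB(r)=\frac1a\iint\zeta_r\,\eta\,D^2u_r\,\Gamma_r,\qquad\bn(r)=\frac1a\iint\zeta_r\,\eta\,\Gamma_r\sim\frac1a .
\]
These are the averages of $\int\zeta D^2u\,\Gamma\,dx$ and $\int\zeta\,\Gamma\,dx$ over the times $r^2t$, with weight $\eta(t)$. A dot denotes the derivative in $s=\log(1/r^2)$.

\step1 The matrix $\bB\beta^{-1}$ is the average of $\nabla\mathbf w$ against $\zeta_r\eta\Gamma_r$, with $\mathbf w$ as in Lemma~\ref{lem:blow}. By (K4), the $L^2(\cQ_R)$ norm of $\nabla\mathbf w$ grows at most polynomially in $R$. So Lemma~\ref{lem:adjoint}(i) gives $\bB\beta^{-1}\to I$. Both matrices are symmetric, hence
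\begin{equation}\label{eq:Bbeta}
\bB=(I+o(1))\beta,\qquad\bB^{-1}=(I+o(1))\beta^{-1}.
\end{equation}
By \eqref{eq:grad}, \eqref{eq:BH} and the slow variation of $a$, on the regular free boundary we have
\begin{equation}\label{eq:Y}
\bB^{-1}\nabla\tau_r=-x+o(1)\ \text{ locally},\qquad|\bB^{-1}\nabla\tau_r|\le CR^2\ \text{ in }\cQ_R,
\end{equation}
for $1\le R\le r_1/r$.

Apply \eqref{eq:green} to $\zeta$ and to $\zeta D^2u$, and use \eqref{eq:fb}. There are no singular points over $\supp\nabla\zeta$, and $\Gamma$ is exponentially small there. Recall also that $|\bB^{-1}|\le Cr^{-1/2}$. Writing $Z$ for the $z$-component of $\bB^{-1}\nabla\tau_r$ and $H=(\bB^{-1})_{zz}$, we obtain, up to errors $O(e^{-c/r^2})$,
\begin{equation}\label{eq:riccati}
\dot\bn=\frac1a\int\zeta_r|t|\eta\,d\omega_r,\qquad
-\dot H=\frac1a\int\zeta_r|t|\eta\;Z\otimes Z\;V_r^2\,d\omega_r .
\end{equation}

\step2 Let $\ell=\log\bn=\log(1/a)+o(1)$. Since $|M|\le C$, the set $D$ contains $\{|z|\le c,\ -2\le t\le-1\}$. Lemma~\ref{lem:adjoint}(ii)--(iii) then gives $\dot\ell\asymp\mu/a$. We insert Lemma~\ref{lem:slices}(ii).

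If $d\ge3$, then $\dot\ell\asymp e^{-(d-2)\ell/2}$, so $e^{(d-2)\ell/2}\asymp s$. If $d=2$, then $\Lambda\sim2/\ell$ and $\dot\ell\asymp1/\ell$, so $\ell^2\asymp s$. In both cases,
\begin{equation}\label{eq:clock}
\frac{\Lambda\mu}a\asymp\Lambda\dot\ell\asymp\frac1s,\qquad\int^s\Lambda\dot\ell\,ds\sim\frac\kappa2\log s .
\end{equation}
The integrand for $-\dot H$ is a nonnegative matrix, so we may restrict it to $|z|\le c$. By \eqref{eq:Y} and Lemma~\ref{lem:adjoint}(ii), $-\dot H\ge(c/s)I$. Therefore all eigenvalues of $H$ tend to $-\infty$.

Now $H^{-1}=\bB_{zz}-\bB_{zy}\bB_{yy}^{-1}\bB_{yz}$. By \eqref{eq:Bbeta} and Lemma~\ref{lem:second}, $a\bB\to A$ and $\bB e\to Me$ for $e\in\Ker A$. It follows that $M_{zz}=\lim H^{-1}=0$, that is,
\[
h=|t|,\qquad D=\{t<0\}.
\]
On the ridge, \eqref{eq:Y} with $r=|z|$ becomes
\begin{equation}\label{eq:ridge}
H(|z|)\nabla m(z)=-z+o(|z|).
\end{equation}
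We claim that $m\ge0$ near $0$. Otherwise, by Lemma~\ref{lem:ridge}(ii), the minimum of $m$ on some arbitrarily small ball is attained at a boundary point $z$. There $\nabla m=-\lambda z$ with $\lambda\ge0$. Then $z\cdot H\nabla m\ge0$, contradicting \eqref{eq:ridge}.

\step3 To control the tails in \eqref{eq:riccati}, we prove that
\begin{equation}\label{eq:speed}
V_r\le CR^2\rho\qquad\text{for }|x|\le R\le r_1/r,\ R\ge1,\ -2\le t\le-1 .
\end{equation}
Let $e\perp\Ker A$ be a unit vector, let $|\sigma|\le\eps/\rho$, and set $\psi=(\de_e+\sigma\de_t)^2u_r$. For $t<0$, this function is caloric in the water and equals $V_r^2(\de_e\tau_r-\sigma)^2\ge0$ on the free boundary. By \eqref{eq:convex} and Lemma~\ref{lem:osc}, the subcaloric function $\psi_-$ has $L^{1/2}$ norm at most $C(\eps\rho^{d-1}+\eps^2\rho^{d-2})$. So $\psi\ge-C\eps$. Away from the axis, interior estimates give $\psi\ge e\cdot Ae-C\eps-o(1)$. For a small fixed $\eps$, Lemma~\ref{lem:pos} gives $\psi\ge0$ in $\cQ_{1/2}\cap\{t<0\}$. Hence the ice contains every segment in this region that has direction $(e,\sigma)$ and endpoints in the ice.

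We use this at scale $r'=8Rr$, and set $\rho'=\rho(r')\le CR\rho$. Let $(x,t)$ be a free boundary point as in \eqref{eq:speed}, and let $x+le$ be the ridge point with the same $z$. By Lemma~\ref{lem:slices}(i), $0<l\le CR\rho'$. Let $\sigma=c/(R\rho')$, with $c$ so small that this slope is admissible and $\sigma l\le\frac12$. Since $m\ge0$, the point $(x+le,t+\sigma l)$ lies in the ice, and so does the segment joining it to $(x,t)$. Thus $\de_e\tau_r(x)\ge\sigma$, which gives \eqref{eq:speed}.

\step4 By \eqref{eq:Y}, \eqref{eq:speed}, Lemma~\ref{lem:adjoint}(iii) and $\rho^2\asymp\Lambda a$, the region $|x|\ge R$ contributes at most $Ce^{-cR^2}\Lambda\mu/a$ to $\dot H$. So we can evaluate \eqref{eq:riccati} by Lemma~\ref{lem:adjoint}(ii), with $h=|t|$. We have
\[
\int G\,dz=(4\pi|t|)^{-d/2},\qquad\int z\otimes z\,G\,dz=2|t|(4\pi|t|)^{-d/2}I .
\]
With $c_0=(4\pi)^{-d/2}$, this gives
\[
\dot\ell=(c_0+o(1))\frac\mu a,\qquad-\dot H=(c_0I+o(1))\frac{\Lambda\mu}a=(I+o(1))\Lambda\dot\ell .
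\]
By \eqref{eq:clock}, $H=-(\frac\kappa2I+o(1))\log s$. The proposition follows from \eqref{eq:ridge}.
\end{proof}

For structural stability we need a weaker statement that is uniform under perturbation. Fix $\delta'$ so small that $m>0$ for $0<|z|\le\delta'$. By Lemma~\ref{lem:ridge}(iii) and Proposition~\ref{prop:unique}, every $\tilde u$ close to $u$ has exactly one singular point over $\cB$, lying over the minimum point $z_0$ of $\tilde m$.

\begin{lemma}\label{lem:opposite}
If $\delta''$ is small and $\tilde u$ is close to $u$, then $\nabla\tilde m(z_0+z)$ and $\nabla m(z)$ do not point in opposite directions for $0<|z|\le\delta''$.
\end{lemma}
\begin{proof}
Suppose this fails for $u_j\to u$ and $z_j\to0$. Translate the singular point of $u_j$ to the origin, so that $m_j\ge m_j(0)=0$. By Lemma~\ref{lem:blow}, there is $r_2$ such that $\beta_j(r)$ is invertible for all $r\le r_2$ and all large $j$. For small $r_2$, the matrix $\bB(r_2)$ has exactly $k$ negative eigenvalues, and so does $\beta(r_2)$ by \eqref{eq:Bbeta}. By continuity, the same holds for all these $\beta_j(r)$.

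Let $S_j(r)$ be the Schur complement of the positive block $(\beta_j)_{yy}$. Then $S_j<0$. Also $S_j\ge-CI$, because $\beta_j\ge-CI$ by \eqref{eq:convex} and $a_j\beta_j$ is close to $A$. On the ridge, with $r^2=|z|^2+m_j(z)$, \eqref{eq:grad} gives
\[
S_j(r)^{-1}\nabla m_j(z)=-z+o(r)\qquad\text{as }(j,z)\to(\infty,0).
\]
Hence $|\nabla m_j|\le C(|z|+\sqrt{m_j})$. Integrating along rays gives $m_j\le C|z|^2$, so $r\le C|z|$. Taking the scalar product with $\nabla m_j$ and using $S_j<0$, we obtain $z\cdot\nabla m_j\ge-o(|z||\nabla m_j|)$. But by Proposition~\ref{prop:law}, $\nabla m_j(z_j)$ is asymptotically opposite to $z_j$, a contradiction.
\end{proof}

\section{Points of rank one and proof of Theorem~\ref{thm:local}}\label{sec:rankone}

\begin{proposition}\label{prop:rankone}
Let $0\in\Sigma_{n-1}(u)$ be nondegenerate, let $\delta'$ be small and let $\tilde u$ be close to $u$. Suppose that the ridge point over $z_0$ lies in $\Sigma_{n-1}(\tilde u)$. Then it is nondegenerate, all other ridge points are regular, and $(z-z_0)\cdot\nabla\tilde m(z)>0$ for $z\neq z_0$.
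\end{proposition}
\begin{proof}
Nondegeneracy follows from (K5). Suppose that the rest fails for $u_j\to u$, points $X_j\in\Sigma_{n-1}(u_j)$ and ridge points $Y_j\ne X_j$, with $X_j,Y_j\to0$. Let $r_j$ be their parabolic distance. Let $\hat u_j$ be the rescaling of $u_j$ by $r_j$ about $X_j$, rotated so that its blow-up is $\frac12x_n^2$. We may assume that the rotations tend to the identity, and that the rescaled $Y_j$ converge to a point $Y=(x',0,t)\ne0$.

\step1 Let $w_j=(\hat u_j-\frac12x_n^2)/r_j$. By (K5) and the subcaloricity of $|w_j|$, we have $|w_j|\le C(1+|x|^2+|t|)^{3/2}$ in $\cQ_{c/r_j}$. By (K4), a subsequence converges to a function $q$, weakly in $H^1_{\rm loc}(\R^{n+1})$ and smoothly off $\{x_n=0\}$. For $t\le0$, $q$ is given by \eqref{eq:cubic}.

We have $\Heat w_j\le0$, $w_j\Heat w_j\ge0$, and $w_j\ge0$ on $\{x_n=0\}$. As in \cite[Proposition 6.7]{FRS}, it follows that $q$ solves the parabolic Signorini problem on $\{x_n=0\}$. So does $\bar q=q-x_nP$. Solutions of this problem with polynomial growth obey the comparison principle.

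Comparing $\bar q$ with its time translates gives $\de_t\bar q\ge0$. Comparing it with its reflections in the planes $\{x_i=\lambda\}$ gives $x_i\de_i\bar q\le0$ for $i<n$. A nonnegative caloric function in a half-space or a quadrant dominates the solution with the same initial data and zero lateral data. Therefore, for all $t$ and all $x_n\ne0$,
\begin{equation}\label{eq:qmono}
\de_t\bar q\ge\alpha|x_n|,\qquad-\operatorname{sgn}(x_i)\,\de_i\bar q\ge2b_i|x_i||x_n|\quad(x_i\ne0).
\end{equation}

\step2 Let $X\in\{x_n=0\}$, $e\perp e_n$ and $\xi,\sigma\in\R$. Suppose that
\begin{equation}\label{eq:hyp}
\de_eq+\xi x_n+\sigma\de_tq\ge c|x_n|\qquad\text{in }X+\cQ_{2\varrho}.
\end{equation}
We claim that there is $\eps>0$ such that, for large $j$, the function $\hat u_j$ is nondecreasing in $X+\cQ_{\varrho/2}$ along all directions $(e'+r_j\xi'e_n,\sigma)$ with $e'\perp e_n$ and $|e'-e|+|\xi'-\xi|<\eps$.

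Indeed, the derivative in such a direction is $r_j(\de_{e'}w_j+\xi'\de_n\hat u_j+\sigma\de_tw_j)$. The three summands are Jacobi fields, locally bounded by (K4). For $(e',\xi')=(e,\xi)$, their sum converges off the plane to the left-hand side of \eqref{eq:hyp}. Its negative part is subcaloric, so it tends to zero locally uniformly. Changing $(e,\xi)$ changes the sum by $O(\eps)$. Hence Lemma~\ref{lem:pos} applies at scale $\varrho$ to a large multiple of the sum.

\step3 By \eqref{eq:qmono}, condition \eqref{eq:hyp} holds with $X=0$, $\varrho=8$, $e=0$, $\sigma=1$ and $\xi=-\de_tP$. So we can move backward in time along a fixed cone of directions without leaving the ice. This rules out $x'=0$, as follows.

If $Y=(0,0,-1)$, we start from the origin and reach the $y$-line through $Y_j$ at time $-\frac12$. But $Y_j$ is the last point of the ice on that line. If $Y=(0,0,1)$, we start from $Y_j$ and reach the $y$-line through the origin at time $\frac12$. But the origin is itself a ridge point.

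So $x'\ne0$. By \eqref{eq:qmono}, condition \eqref{eq:hyp} holds at $X=Y$, for small $\varrho$, with $e=-x'/|x'|$, $\sigma=0$ and $\xi=-\de_eP(Y)$. Thus $u_j$ is nondecreasing near $Y_j$ along an open set of spatial directions. No element of $\cP$ has this property near $0$, so $Y_j$ is regular, and $\tau_j$ has negative derivative along these directions. Their projections to the $z$ variables cover a fixed neighborhood of $e$. Since $\nabla\tau_j=(0,\nabla m_j)$ at $Y_j$, the required inequality holds for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $(x_0,t_0)=0$. If $k\ge1$, Propositions~\ref{prop:law} and~\ref{prop:rankone} let us choose $\delta'$ so that $z\cdot\nabla m>0$ for $0<|z|\le\delta'$. For $\tilde u$ close to $u$, the function $\tilde m$ has an interior minimum, which gives a point of $\Sigma_k(\tilde u)$ by Lemma~\ref{lem:ridge}(iii). For $k=0$, this point is the maximum of $\tilde\tau$. It is unique and nondegenerate by Proposition~\ref{prop:unique} or~\ref{prop:rankone}. This proves (a).

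For (b), let $\bar y(z)$ be the ridge of $u$ and set
\[
Y=\sqrt{m(z)-\tau(y,z)}\,\frac{y-\bar y(z)}{|y-\bar y(z)|},\qquad Z=\sqrt{m(z)}\,\frac z{|z|},
\]
each extended by zero where its denominator vanishes. The map $(Y,Z)$ is continuous on $\cB$. It is injective by the strict monotonicity of $m$ and $\tau$ along rays, and so it is open by invariance of domain. Clearly $\tau=|Z|^2-|Y|^2$. Finally, (c) follows by integrating Proposition~\ref{prop:law}.
\end{proof}

\section{Construction of perturbations}\label{sec:perturb}

Let $\sS_{\rm sm}$ be the set of solutions whose lateral datum $\mathsf b$ is smooth on $\de\Omega\times\R$, vanishes for $t\le t_{\mathsf b}$ for some $t_{\mathsf b}\in(0,T)$, and satisfies $\de_t\mathsf b>0$ for $t>t_{\mathsf b}$. We regard these solutions as defined for all times. The set $\sS_{\rm sm}$ is dense in $\sS$: delay and mollify the datum, and add a small increasing function of time, as in \cite[Lemma 7.1]{CF}.

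Fix $u\in\sS_{\rm sm}$. Given $g_1,\dots,g_N\in C_c^\infty(\de\Omega\times(t_{\mathsf b},T))$ and a small $\xi\in\R^N$, let $u^\xi\in\sS_{\rm sm}$ have datum $\mathsf b+\sum\xi_ig_i$.

\subsection{Linearization and controllability}
The next two lemmas are uniform-norm counterparts of \cite[Lemma 3.1, Proposition 3.9]{CF}.

\begin{lemma}\label{lem:lin}
There is a unique Jacobi field $\varphi_{g_i}^\xi\in C(\overline Q)$ of $u^\xi$ with lateral values $g_i$ and zero initial values. It depends continuously on $\xi$. As $\eps\to0^+$ and $\eta'\to\eta$, we have $(u^{\xi+\eps\eta'}-u^\xi)/\eps\to\sum\eta_i\varphi_{g_i}^\xi$ uniformly.
\end{lemma}
\begin{proof}
Uniqueness follows from the maximum principle. Since $\de_t\mathsf b>0$ on $\supp g_i$, comparison gives
\[
u^\xi(x,t-C\eps)\le u^{\xi+\eps\eta'}(x,t)\le u^\xi(x,t+C\eps).
\]
So the difference quotients are bounded by $C\de_tu^\xi+o(1)$, locally uniformly in $Q$. They are caloric on compact subsets of the water for small $\eps$, and they vanish before the supports of the $g_i$ begin. At later times they are caloric near the lateral boundary, with smooth boundary values. Hence they subconverge uniformly to a Jacobi field with the stated data, and uniqueness gives full convergence. The same compactness argument, with the bound $|\varphi^\xi_{g_i}|\le C\de_tu^\xi$ and (K1), gives continuity in $\xi$.
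\end{proof}

We write $\varphi_g$ when $\xi=0$.

\begin{lemma}\label{lem:control}
Let $t_1\in(t_{\mathsf b},T)$ and $O=\{x\in\Omega:u(x,t_1)>0\}$. The functions $\varphi_g(\cdot,t_1)$, with $g\in C_c^\infty(\de\Omega\times(t_{\mathsf b},t_1))$, are dense in $C_0(O)$.
\end{lemma}
\begin{proof}
Let $\nu$ be a finite measure on $O$ that annihilates them. Let $\mathbf g$ be the Green function of $\{u>0\}\cap Q$, and set $\psi(Y)=\int\mathbf g((x,t_1),Y)\,d\nu(x)$. Then $\Heat^*\psi=0$ in the water for $t<t_1$.

Let $g\in C_c^\infty(\R^{n+1})$ be supported close to a point of $\de\Omega\times(t_{\mathsf b},t_1)$. In the water we have $\varphi_g=g+\int\mathbf g(\cdot,Y)\Heat g(Y)\,dY$, and so $\int\psi\,\Heat g=0$. This says that $\psi$, extended by zero outside $\Omega$, solves $\Heat^*\psi=0$ across the lateral boundary. By analyticity in space, $\psi$ vanishes near that boundary.

Each component of $\{u(\cdot,t)>0\}$ reaches $\de\Omega$, because $u(\cdot,t)$ is subharmonic. By analyticity again, $\psi\equiv0$ for $t_{\mathsf b}<t<t_1$. Since $\psi(\cdot,t)\,dx\rightharpoonup\nu$ in $O$ as $t\uparrow t_1$, we get $\nu=0$.
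\end{proof}

\begin{lemma}\label{lem:jets}
If $X\in\Sigma(u)$ has rank at least two, there are $g_0,\dots,g_n$ such that no nontrivial linear combination of the $\varphi_{g_i}$ is flat at $X$.
\end{lemma}
\begin{proof}
Choose $f_0,\dots,f_n\in C_c^\infty(\R^n\setminus\Ker A)$ whose caloric extensions $h_i$ from time $-1$ have linearly independent vectors $(h_i(0),\nabla h_i(0))$. This is possible because $G(\cdot,-1)$ and the functions $x_iG(\cdot,-1)$ are linearly independent on every open set.

For small $r$, Lemma~\ref{lem:control} gives data $g_i$, vanishing from the rescaled time $-1$ on, such that $\varphi_i^r=\varphi_{g_i}(X+(rx,r^2t))$ satisfies $|\varphi^r_i(\cdot,-1)-f_i|\le r$. By the maximum principle the $\varphi_i^r$ are uniformly bounded for $t\ge-1$, and so they converge to $h_i$ off the axis as $r\to0$. Suppose that a unit combination of them is flat along a sequence $r\to0$. By Lemma~\ref{lem:three}(a), a unit combination of the $h_i$ is then flat, which is impossible.
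\end{proof}

\subsection{Density of Morse solutions}

\begin{proposition}\label{prop:dense}
For every compact $K\subset Q$, the set $\cG_K$ is dense in $\sS$.
\end{proposition}
\begin{proof}
\step1 We first remove the degenerate points. By (K6), we may start from $u\in\sS_{\rm sm}$ whose rank-one points in $K$ are nondegenerate. These points are isolated by Theorem~\ref{thm:local}(a), so the other singular points in $K$ form a compact set $K_0$.

By Lemmas~\ref{lem:jets} and~\ref{lem:flat}, there are $g_1,\dots,g_N$ such that, at each point of $K_0$, the $\varphi_{g_i}$ span a space of dimension at least $n+1$ modulo flat fields. For a small $\eps>0$, consider the set
\[
\cM=\{(X,\xi):X\in K\text{ is a degenerate singular point of }u^\xi,\ |\xi|\le\eps\}.
\]
It is compact by Theorem~\ref{thm:local}(a). If $(X,\xi)\in\cM$, then $X$ is close to $K_0$ and so has rank at least two. By Lemmas~\ref{lem:flat} and~\ref{lem:lin}, the $\varphi^\xi_{g_i}$ still span at least $n+1$ dimensions modulo the fields that are flat at $X$. Therefore the subspace
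\[
T_{X,\xi}=\Big\{(\mathbf v,\eta)\in\R^{n+1}\times\R^N:\ \mathbf v\cdot\nabla_{x,t}u^\xi+\sum\eta_i\varphi^\xi_{g_i}\text{ is flat at }X\Big\}
\]
has dimension at most $N$. Since $X$ is degenerate, it contains a nonzero vector with $\eta=0$.

Let $\cM\ni(X_j,\xi_j)\to(X,\xi)$, with normalized secants converging to $(\mathbf v,\eta)$. By Lemma~\ref{lem:lin} and (K1),
\[
\frac{u^{\xi_j}(X_j+\cdot)-u^\xi(X+\cdot)}{|(X_j-X,\xi_j-\xi)|}\longrightarrow\Big(\mathbf v\cdot\nabla_{x,t}u^\xi+\sum\eta_i\varphi^\xi_{g_i}\Big)(X+\cdot).
\]
By Lemma~\ref{lem:flat}, $(\mathbf v,\eta)\in T_{X,\xi}$. So every tangent cone of $\cM$ lies in an $N$-plane on which the projection $\pi(X,\xi)=\xi$ is not injective. The cone criterion \cite[Lemma 15.13]{Mat} shows that $\cM$ is covered by countably many Lipschitz $N$-dimensional graphs. The tangential Jacobian of $\pi$ vanishes almost everywhere on $\cM$, and the area formula gives $|\pi(\cM)|=0$. Thus, for almost every small $\xi$, all singular points of $u^\xi$ in $K$ are nondegenerate.

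\step2 We may now assume that $u\in\sS_{\rm sm}$ has finitely many singular points in $K$, all nondegenerate. By Theorem~\ref{thm:local}(a) and (K3), small perturbations add no new ones and keep distinct times distinct. So it suffices to separate two points $X_1=(x_1,t_0)$ and $X_2=(x_2,t_0)$.

Let $\phi\in C_c^\infty(\Omega)$ equal $1$ near $x_1$ and $-1$ near $x_2$. For small $r$, use Lemma~\ref{lem:control} at $t_1=t_0-2r^2$ to find $g$ with $|\varphi_g-\phi\theta|\le e^{-1/r^2}$ at time $t_1$. For $t\ge t_1$, the subcaloric functions $|\varphi_g\mp\theta|$ are locally bounded independently of $r$. Hence
\[
|\varphi_g-\theta|\le Ce^{-c/r^2}\ \text{ in }X_1+\cQ_r,\qquad|\varphi_g+\theta|\le Ce^{-c/r^2}\ \text{ in }X_2+\cQ_r .
\]
Let $u^\eps$ have datum $\mathsf b+\eps g$, and let $\psi_\eps=[u^\eps-u(\cdot,\cdot+\frac\eps2)]/\eps$. This function is supercaloric where $u(\cdot,\cdot+\frac\eps2)>0$ and nonnegative elsewhere. As $\eps\to0^+$, in $X_1+\cQ_r$,
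\[
\psi_\eps\to\varphi_g-\tfrac12\theta\ge cu-Ce^{-c/r^2}.
\]
For small fixed $r$ and all small $\eps$, Lemma~\ref{lem:pos} gives $\psi_\eps\ge0$ in $X_1+\cQ_{r/2}$. So $\tau^\eps\le\tau-\frac\eps2$ near $x_1$. The same argument for $[u(\cdot,\cdot-\frac\eps2)-u^\eps]/\eps$ gives $\tau^\eps\ge\tau+\frac\eps2$ near $x_2$. Each singular time equals the local value of $\min_z\max_y\tau^\eps$. The two times are therefore at most $t_0-\frac\eps2$ and at least $t_0+\frac\eps2$, respectively.
\end{proof}

\begin{remark}\label{rem:converse}
Let the origin be singular of rank at least two. There are two further descriptions of nondegeneracy.

First, suppose that $\de_eu$ is flat. Then $e\in\Ker A$, and \eqref{eq:BH} gives $|\de_eu|\le Cr^{5/4}\theta$ in $\cQ_r$. Sliding a point of the ice back to the slice $z=0$ gives $m(re)\le Cr^{9/4}$. So the law in Theorem~\ref{thm:local}(c) fails at every degenerate point.

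Second, let $u\in\sS_{\rm sm}$. The origin is nondegenerate if and only if every nearby $\tilde u$ has a singular point within Euclidean distance $C\|\tilde u-u\|_\infty$ of it. Indeed, if the point of Theorem~\ref{thm:local}(a) moved faster along a sequence, Lemma~\ref{lem:flat} would produce a nontrivial flat derivative of $u$. Conversely, the bound and Lemma~\ref{lem:flat} show that every $\varphi_g$ agrees with a space-time derivative of $u$ modulo flat fields. By Lemma~\ref{lem:jets}, the $n+1$ partial derivatives of $u$ are then independent modulo flat fields.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Finiteness and openness follow from Theorem~\ref{thm:local}(a) and (K3), and density is Proposition~\ref{prop:dense}. It remains to construct the conjugacy.

Choose a compact neighborhood $F'$ of $F$ such that the graph of $\tau|_{F'}$ lies in $K$ and has no singular point over $\de F'$. Let $P\subset F'$ be the finite set of spatial positions of the singular points. Surround them by small disjoint boxes as in Lemma~\ref{lem:ridge}. All limits below are taken as $\tilde u\to u$.

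\step1 Since the singular times are distinct, there are diffeomorphisms $\sigma$ of $[0,T]$ that send them to the corresponding times of $\tilde u$ and tend to the identity in $C^2$. Similarly, let $T_1$ be a diffeomorphism of $\R^n$ that tends to the identity in $C^2$ and acts on each box as the translation matching the singular points.

In each box, let $\bar y(z)$ and $\tilde y(z)$ be the ridges of $\tau$ and $\tilde\tau\circ T_1$. Let $\phi$ be a fixed cutoff, supported inside the box and equal to one near its center. Set
\[
T_2(y,z)=\big(y+\phi(y,z)(\tilde y(z)-\bar y(z)),\,z\big),\qquad f=\sigma^{-1}\circ\tilde\tau\circ T_1\circ T_2,
\]
with $T_2$ equal to the identity outside the boxes. By Lemma~\ref{lem:ridge} and (K2), $\tilde y\to\bar y$ uniformly, and in $C^1_{\rm loc}$ away from $z=0$. So $T_2$ is a homeomorphism.

Let $\mathcal D$ be the union of the sets $\{z=0\}\cap\supp\phi$. We have $f=\tau$ on $P$. Also, $f\to\tau$ uniformly on $F'$ and in $C^1_{\rm loc}(F'\setminus\mathcal D)$. In the boxes, $\nabla_yf\to\nabla_y\tau$ locally uniformly away from $P$. Finally, $f$ and $\tau$ have the same ridge in a fixed neighborhood of $P$.

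\step2 Let $\eps$ be small and let $P_\eps$ be the $\eps$-neighborhood of $P$. For $\tilde u$ close to $u$, we construct a smooth vector field $W$ on $F'\setminus P$ with $|W|\le1$, along which both $\tau$ and $f$ have positive derivative. It will be tangent to the $y$ directions near $\mathcal D\setminus P$, and independent of $\tilde u$ outside $P_\eps$.

By a partition of unity, it suffices to choose $W$ locally. Outside $P_{\eps/2}$, we use multiples of $(\nabla_y\tau,0)$ near $\mathcal D$ and of $\nabla\tau$ elsewhere. In $P_\eps$, off the ridge, we use the constant direction $(\bar y(z)-y,0)$ frozen at the given point; this is admissible by Lemma~\ref{lem:ridge}(i). At a ridge point with $z\ne0$, the gradients of $\tau$ and $f$ are nonzero and not opposite, by Lemma~\ref{lem:opposite} or Proposition~\ref{prop:rankone}. There we use their bisector.

\step3 An arc of an orbit of $W$ with diameter at least $4\eps$ has length at least $\eps$ outside $P_\eps$. So $\tau$ increases along it by at least some $\delta>0$ that does not depend on $\tilde u$. Take $\tilde u$ so close to $u$ that $|f-\tau|<\delta$.

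Let $x\in F\setminus P$, say with $f(x)\le\tau(x)$, and follow the orbit of $x$ forward. If it leaves $B_{4\eps}(x)$, then $f>\tau(x)$ at the exit point. Otherwise, since the derivative of $\tau$ along $W$ is bounded below away from $P$, the orbit converges to some $x_0\in P$. In that case $f(x_0)=\tau(x_0)>\tau(x)$. Either way, there is a unique point $\Phi_1(x)$ on the orbit with $f(\Phi_1(x))=\tau(x)$, and $|\Phi_1(x)-x|\le4\eps$. If $f(x)>\tau(x)$, we follow the orbit backward. On $P$, let $\Phi_1$ be the identity.

The map $\Phi_1$ is injective, because $\tau$ is strictly increasing along orbits. It is continuous off $P$, because $f$ is strictly increasing along orbits. As $x\to x_0\in P$, the oscillation of $f$ on the arc from $x$ to $\Phi_1(x)$ tends to zero. Such an arc cannot cross a fixed annulus around $x_0$, so $\Phi_1$ is continuous on $P$ as well. Then $\Phi=T_1\circ T_2\circ\Phi_1$ is an embedding of $F$, is $5\eps$-close to the identity, and satisfies $\tilde\tau\circ\Phi=\sigma\circ\tau$.
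\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:morse}]
Let $\cG$ be the intersection of the sets $\cG_K$ along a compact exhaustion of $Q$. It is residual by Theorem~\ref{thm:main}, and the first claim follows from Theorem~\ref{thm:local}.

The set $I$ is a compact smooth domain, and $-\tau$ attains its maximum over $I$ exactly on $\de I$. Apart from finitely many points, $-\tau$ is smooth with nonzero gradient. At a point of $\Sigma_k$ it has a topologically nondegenerate critical point of index $k$, by Theorem~\ref{thm:local}(b). The remaining claims are the Morse relations for such functions \cite{Mor}.
\end{proof}

\end{document}
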